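\documentclass{elsart}

\usepackage{amsmath,amssymb,amsfonts}

\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Ann}{\mathrm{Ann}}
\newcommand{\Syz}{\mathrm{Syz}}
\newcommand{\BS}{\mathrm{BS}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\begin{frontmatter}

\title{Single exponential bounds\\for the Bernstein--Sato polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This article proves an effective form of Bernstein's functional equation.
For a polynomial $f$ of degree $d$ in $n$ variables, with arbitrary singularities, the equation $Pf^{s+1}=b_f(s)f^s$ has a solution $P$ of degree $(d+1)^{O(n)}$.
This is optimal up to the constant in the exponent.
The same bound holds for generators of the annihilator of $f^s$.
Hence the Bernstein--Sato polynomial can be computed in single exponential time.
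The proof replaces the Brieskorn lattice by a lattice in the Gauss--Manin system of $f^s$ twisted by a general Gaussian.
We also obtain a single exponential algorithm for the Betti numbers of singular complex projective varieties.
\end{abstract}

\begin{keyword}
Bernstein--Sato polynomial \sep Weyl algebra \sep degree bound \sep complexity \sep Gauss--Manin system \sep Brieskorn lattice \sep de Rham cohomology
\MSC 13N10 \sep 14F10 \sep 32S40 \sep 68W30
\end{keyword}

\end{frontmatter}

\section{Introduction}

Let $f$ be a polynomial of degree $d\ge1$ in $n$ variables over a field of characteristic zero.
I.N.~Bernstein \cite{Ber72} proved that there are a polynomial $b\ne0$ and a differential operator $P$, with coefficients polynomial in the variables and in $s$, such that
\begin{equation}\label{fe}
Pf^{s+1}=b(s)f^s.
\end{equation}
The monic $b$ of least degree is the Bernstein--Sato polynomial $b_f$.
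By M.~Kashiwara \cite{Kas76}, its roots are negative rational numbers.
They determine the eigenvalues of the local monodromies and the log canonical threshold of $f$; see the survey \cite{AJN21}.

For an isolated singularity, B.~Malgrange \cite{Mal75} expressed the Bernstein--Sato polynomial through the saturation of the Brieskorn lattice.
M.~Schulze \cite{Sch04} turned this description into an efficient algorithm.
It works in a module of finite rank over a commutative ring, where a priori degree bounds are available.

For arbitrary $f$, the algorithms of T.~Oaku \cite{Oak97} and M.~Noro \cite{Nor02} use Gr\"obner bases in rings of differential operators.
The general bounds for such bases, due to A.~Chistov and D.~Grigoriev \cite{CG09} and to M.~Aschenbrenner and A.~Leykin \cite{AL09}, are doubly exponential in $n$.
So are the bounds of J.~Gago-Vargas, M.I.~Hartillo-Hermoso and J.M.~Ucha-Enr\'iquez \cite{GHU05} for computing the annihilator of $f^s$.
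To our knowledge, no better bound was known for the computation of $b_f$ or for the operator $P$ belonging to $b_f$.

In commutative algebra, both kinds of growth occur.
Ideal membership needs doubly exponential degrees, by E.~Mayr and A.~Meyer \cite{MM82}.
The Nullstellensatz needs only single exponential degrees, by W.D.~Brownawell \cite{Bro87} and J.~Koll\'ar \cite{Kol88}.
We show that Bernstein's equation behaves like the Nullstellensatz.
There is an absolute constant $C$ such that (\ref{fe}) holds with $b=b_f$ and
\[
\deg P\le(d+1)^{Cn}
\]
for every $f$ (Theorem \ref{main}).
This is a special case of a bound for all membership and syzygy problems in the module of multiples of $f^s$ (Theorem \ref{member}).

In Section \ref{gm}, we embed this module in a vector space of finite dimension over a field of rational functions.
We bound the degrees of the coordinates of its elements.
The dimension counts go back to Bernstein and L.~Lipshitz \cite{Lip88}.
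Spaces of this kind, with a shift operator in $s$, were studied by F.~Loeser and C.~Sabbah \cite{LS91}.
Single exponential bounds for Picard--Fuchs operators of rational functions are due to A.~Bostan, P.~Lairez and B.~Salvy \cite{BLS13}.

In Section \ref{lat}, we prove the main results.
There are three steps:
\begin{enumerate}
\item A submodule is replaced by a lattice over a polynomial ring in the single variable $s$.
This lattice is reached after few saturation steps, by an argument in the spirit of R.~G\'erard and A.H.M.~Levelt \cite{GL73}.
\item Membership in the lattice is a problem of linear algebra.
Its solution has a denominator which is itself a differential operator.
\item The denominator depends on the choice of a Gaussian.
We remove it by varying this choice and taking commutators.
\end{enumerate}

In Section \ref{ex}, we deduce that $b_f$ can be computed in time $(d+1)^{O(n^2)}$, and we show by an example that the degree bound has the right order.
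The bounds are theoretical, and we have not tried to optimize $C$.

In Section \ref{coh}, we compute the Betti numbers of an arbitrary complex projective variety in single exponential time.
This part uses only the bound for $\deg b_f$, together with results on Hodge modules.
Algorithms for de Rham cohomology based on Gr\"obner bases were given by T.~Oaku and N.~Takayama \cite{OT99} and U.~Walther \cite{Wal00}.
Single exponential algorithms were found by P.~Scheiblechner \cite{Sch12} for smooth projective varieties, and by S.~Basu \cite{Bas06} for a fixed number of Betti numbers.
We know of no earlier one that gives all Betti numbers in the singular case.

Throughout, we put
\[
D=(d+1)^n,\qquad E=(n+1)D.
\]
For $j\ge1$, we write $\poly(j,D)$ for a quantity that is at most $(jD)^C$ with an absolute constant $C$.
Note that $n\le D$ and $d\le D$.
All such constants can be read off from the proofs.

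\section{The generic Gauss--Manin system}\label{gm}

Let $K$ be a field of characteristic zero, $x=x_1,\dots,x_n$, and $f\in K[x]$ of degree $d\ge1$.
Let $A=K\langle x,\partial\rangle$ be the Weyl algebra.
We denote by $A_j\subset A$ and $A[s]_j\subset A[s]$ the spaces of operators of total degree at most $j$ in $x$, $\partial$ and $s$.
We consider the $A[s]$--module
\[
W=K[s,x,f^{-1}]f^s
\]
and its element $u=f^s$.
The shift $T\bigl(g(s,x)f^s\bigr)=g(s+1,x)f^{s+1}$ is an $A$--linear automorphism of $W$ with $Ts=(s+1)T$.

The module $W$ is the union of the increasing sequence of spaces
\[
W_j=\bigl\{gf^{s-j}\;\big\vert\;g\in K[s,x],\ \deg_xg\le(d+1)j,\ \deg_sg\le j\bigr\}.
\]
One checks that $A[s]_1W_j\subset W_{j+1}$ and $T^{\pm1}W_j\subset W_{j+d}$.
Counting monomials gives
\begin{equation}\label{dim}
\dim_{K(s)}K(s)W_j\le D\binom{j+n}{n},\qquad\dim_KW_j\le E\binom{j+n+1}{n+1}.
\end{equation}
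We shall also use that, for $k,j\ge1$ and $J\ge2kj$,
\begin{equation}\label{ratio}
\binom{J+j+k}{k}\le\Bigl(1+\frac jJ\Bigr)^k\binom{J+k}{k}<2\binom{J+k}{k}.
\end{equation}

Once the shift is included among the operators, $W$ has a presentation of small degree.

\begin{lem}\label{pres}
Let $W'$ be an $A[s]$--module with an $A$--linear automorphism $T$ such that $Ts=(s+1)T$.
Let $u'\in W'$ satisfy
\begin{equation}\label{rel}
Tu'=fu',\qquad\partial_iTu'=(s+1)\partial_i(f)u'\quad(1\le i\le n).
\end{equation}
Then there is an $A[s]$--linear map $W\to W'$ which commutes with $T$ and sends $u$ to $u'$.
\end{lem}
\begin{pf}
By the first relation, $T^{-j}u'=fT^{-j-1}u'$.
Hence $gf^{s-j}\mapsto gT^{-j}u'$ is well defined.
It is $K[s,x]$--linear and commutes with $T$.
By the second relation, $\partial_iT^{-j}u'=(s-j)\partial_i(f)T^{-j-1}u'$, so the map commutes with $\partial_i$.\qed
\end{pf}

The element $u\in W$ satisfies (\ref{rel}).
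For an invertible symmetric matrix $a\in K^{n\times n}$, we put
\[
\xi_i=\partial_i+\sum_{k=1}^na_{ik}x_k.
\]
Then $[\xi_i,\xi_k]=0$ and $[\xi_i,x_k]=\delta_{i,k}$, and $x$ and $\xi$ generate $A$.
We shall work with the commutative rings
\[
R=K[s,\xi]\quad\subset\quad S=K(\xi)[s]\quad\subset\quad Q=K(s,\xi).
\]
The monomials $x^\alpha$ form a basis of $A[s]$ as a left $R$--module.

\begin{lem}\label{tf}
The $R$--module $W$ is torsion free.
\end{lem}
\begin{pf}
Let $0\ne g\in K(s)(x)$.
Then $\xi_i(gf^s)=((ax)_i\,g+g')f^s$, where the rational function $g'$ has smaller degree in $x$ than $g$.
Let $0\ne h\in R$ have the form $h_0$ as its part of highest degree in $\xi$.
Then $h\cdot gf^s=(h_0(s,ax)g+g'')f^s$, where $g''$ has smaller degree in $x$ than $h_0(s,ax)g\ne0$.\qed
\end{pf}

\begin{defn}
We call the $Q$--vector space $H=Q\otimes_RW$ the generic Gauss--Manin system of $f$ with respect to $a$.
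\end{defn}

It is the generic member of the family of twisted de Rham cohomology groups of $f^s\exp(\frac12x^tax-\xi\cdot x)$.
By Lemma \ref{tf}, $W\subset H$.
The operators $x_i$ and $T^{\pm1}$ extend to $H$ by the rules
\begin{equation}\label{rules}
x_i(cv)=c\,x_iv-\frac{\partial c}{\partial\xi_i}\,v,\qquad T^{\pm1}(cv)=c(s\pm1,\xi)\,T^{\pm1}v\qquad(c\in Q).
\end{equation}

\begin{lem}\label{count}
Let $j\ge1$.
Any $2E$ elements of $W_j$ satisfy a non--trivial $R$--linear relation with coefficients of degree at most $J=2(n+1)j$.
\end{lem}
\begin{pf}
The tuples of coefficients form a $K$--vector space of dimension $2E\binom{J+n+1}{n+1}$.
It is mapped linearly to $W_{J+j}$, which has smaller dimension by (\ref{dim}) and (\ref{ratio}).\qed
\end{pf}

The dimension of $H$ may be much smaller than $2E$, so counting does not find all relations.
The remaining ones are recovered from Lemma \ref{pres}.

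\begin{prop}\label{coord}
We have $r=\dim_QH<2E$.
For every $j\ge1$, there is a $Q$--isomorphism $H\to Q^r$ which maps $W_j$ to vectors with entries in $R$ of degree $\poly(j,D)$.
This bound does not depend on $a$.
\end{prop}
\begin{pf}
We write $T'=T^{-1}$ and $\Sigma=\{x_1,\dots,x_n,T,T'\}$.
Let $J=4(n+1)dE$.
We call a family in $W$ admissible if it satisfies no non--trivial $R$--linear relation with coefficients of degree at most $J$.

\emph{A finite cover of $H$.}
We start with the admissible family $B=(u)$.
As long as there are $b\in B$ and $\sigma\in\Sigma$ such that $(B,\sigma b)$ is admissible, we append $\sigma b$ to $B$.
The first $2E$ elements obtained in this way would lie in $W_{2dE}$.
By Lemma \ref{count}, the process therefore stops with $\vert B\vert<2E$.
For all $b\in B$ and $\sigma\in\Sigma$, there is then a relation
\begin{equation}\label{border}
h_{\sigma,b}\,\sigma b=\sum_{b'\in B}c_{\sigma,b,b'}\,b'
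\end{equation}
of degree at most $J$.
Since $B$ is admissible, $h_{\sigma,b}\ne0$.
If $\sigma b$ was appended to $B$ as the element $b'$, we choose the relation $\sigma b=b'$.
The product $h$ of all $h_{\sigma,b}$ has degree at most $\eta=2(n+2)EJ$.

Let $V$ be the $Q$--vector space with basis $(v_b)_{b\in B}$.
We let $\sigma\in\Sigma$ act on the $v_b$ by (\ref{border}), and on $V$ by (\ref{rules}).
These operators need not commute, and $T'$ need not be inverse to $T$.
The map $\pi\colon V\to H$, $v_b\mapsto b$, commutes with $\Sigma$.
Every $v_b$ arises from $v_u$ by applying elements of $\Sigma$.

\emph{Growth of degrees.}
Let $V_\ell$ be the $K$--span of all vectors that arise from a basis vector by applying at most $\ell$ operators from $\Sigma\cup\{s,\xi_1,\dots,\xi_n\}$.
We put
\[
h_\ell=\prod_{\vert i\vert\le\ell}h(s+i,\xi)^\ell.
\]
By (\ref{rules}), each of these operators maps $h_\ell^{-1}R^B$ to $h_{\ell+1}^{-1}R^B$.
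It raises the degree of the entries, as rational functions, by at most $\eta$.
Hence
\begin{equation}\label{growth}
\text{the entries of vectors in $h_\ell V_\ell$ lie in $R$ and have degree at most $(2\ell+2)\ell\eta$.}
\end{equation}

\emph{The kernel of $\pi$.}
Let $U_0\subset V$ be the $Q$--span of the following vectors of $V_{d+1}$:
\begin{enumerate}
\item $[\sigma,\sigma']v_b$ for $\sigma,\sigma'\in\{x_1,\dots,x_n,T\}$ and $b\in B$,
\item $(TT'-1)v_b$ and $(T'T-1)v_b$ for $b\in B$,
\item $(T-f)v_u$ and $(\partial_iT-(s+1)\partial_i(f))v_u$ for $1\le i\le n$.
\end{enumerate}
Here $\partial_i$ stands for $\xi_i-\sum_ka_{ik}x_k$, and monomials in $x$ are applied in a fixed order.
We put $U_{i+1}=U_i+\sum_{\sigma\in\Sigma}\sigma U_i$.
By (\ref{rules}), this is a $Q$--subspace spanned by vectors of $V_{d+i+2}$.
The chain is constant as soon as two consecutive terms agree.
Hence $U=U_{2E}$ is stable under $\Sigma$.
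It is clearly contained in $\ker\pi$.

The operators in (1) and (2) are $Q$--linear up to a shift of $s$, so they vanish on $V/U$.
Thus $V/U$ and the class of $v_u$ satisfy the hypotheses of Lemma \ref{pres}.
We obtain a $Q$--linear map $H\to V/U$ with $b\mapsto v_b$ for all $b\in B$.
It is surjective, and its composition with $\pi$ is the identity of $H$.
Hence $H=V/U$ and $r<2E$.

By (\ref{growth}), $U$ has a basis of polynomial vectors of degree $\poly(1,D)$.
By Cramer's rule, $U$ is the kernel of a surjection $\Pi\colon V\to Q^r$ given by a polynomial matrix of degree $\poly(1,D)$.
Finally, $W_j$ is spanned by the elements $s^ix^\alpha T'^ju$ with $i\le j$ and $\vert\alpha\vert\le(d+1)j$.
So $W_j\subset\pi(V_\ell)$ for $\ell=(d+3)j$.
By (\ref{growth}), the isomorphism induced by $h_\ell\Pi$ has the required property.\qed
\end{pf}

\begin{exmp}\label{run}
Let $n=1$ and $f=x^d$.
From $x\partial=\xi x-1-ax^2$ we get
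\[
a\,x^{i+2}u=\xi\,x^{i+1}u-(ds+i+1)\,x^iu\qquad(i\in\ZZ).
\]
Hence $u$ and $xu$ span $H$.
A comparison of the highest and the lowest powers of $x$ shows that they are independent, so $r=2$.
\end{exmp}

\section{Lattices and differential operators}\label{lat}

We say that a statement holds for general $a$ if it holds for all symmetric matrices over $K$ outside the zero set of some non--zero polynomial.
The symbol of an operator $0\ne P\in A$ is its part of highest total degree, a form in $2n$ commuting variables.
For a subspace $I\subset A$, we denote by $Z(I)$ the cone of common zeros of the symbols of its elements, over an algebraic closure.
We write $A_jI$ for the span of the products of elements of $A_j$ and $I$.

The following lemma is a Noether normalization for the Weyl algebra.

\begin{lem}\label{noether}
Let $Z$ be a closed cone of dimension at most $n$ in affine $2n$--space.
For general $a$, the cone $Z$ meets $\{\xi=0\}$ at most in the origin.
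If $Z=Z(I)$ with $I\subset A_\lambda$, then for these $a$ and all $j$
\begin{equation}\label{nn}
A_j\subset\sum_{\vert\alpha\vert\le n\lambda}K[\xi]_{\le j-\vert\alpha\vert}\,x^\alpha+A_jI.
\end{equation}
\end{lem}
\begin{pf}
A point $(x,p)\ne0$ lies in $\{\xi=0\}$ if and only if $p+ax=0$.
For $x=0$, this is impossible.
For $x\ne0$, it imposes $n$ independent conditions on the symmetric matrix $a$.
Since the projectivization of $Z$ has dimension less than $n$, the first claim follows.

Modulo $\xi$, the symbols of $I$ generate a homogeneous ideal of $K[x]$ with no zero other than the origin.
It is generated in degree at most $\lambda$.
Hence it is the unit ideal or contains a regular sequence of $n$ forms of degree $\lambda$.
In both cases, it contains all monomials of degree greater than $n\lambda$.
By induction on the degree, the $x^\alpha$ with $\vert\alpha\vert\le n\lambda$ generate $K[x,\xi]$ modulo the symbols, as a graded $K[\xi]$--module.
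Lifting symbols to operators gives (\ref{nn}) by induction on $j$.\qed
\end{pf}

The next lemma will remove denominators.
Its last step is the usual proof that $A$ is simple.

\begin{lem}\label{unit}
Let $I\subset A$ be a subspace such that $I\cap K[\xi]\ne0$ for general $a$.
Then $AI=A$.
If $I\subset A_\lambda$, then $1\in A_{2\lambda(n\lambda+1)}I$.
\end{lem}
\begin{pf}
Suppose that $Z(I)$ contains a closed cone $Z$ of dimension $n$.
By Lemma \ref{noether}, for general $a$, the map $\xi$ from $Z$ to affine $n$--space is finite, and hence surjective.
But the symbol of a non--zero element of $I\cap K[\xi]$ vanishes on $Z$, a contradiction.
So $\dim Z(I)<n$, and $A/AI=0$ by Bernstein's inequality \cite{Ber72}.

Now let $I\subset A_\lambda$.
We choose $a$ such that (\ref{nn}) holds and there is an element $0\ne h\in I\cap K[\xi]$.
Let $g=h^{n\lambda+1}$ and $\gamma=\deg g\le\lambda(n\lambda+1)$.
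By Leibniz' rule,
\[
g\,x^\alpha=\sum_{\beta\le\alpha}\binom\alpha\beta x^{\alpha-\beta}\,\frac{\partial^{\vert\beta\vert}g}{\partial\xi^\beta}.
\]
For $\vert\alpha\vert\le n\lambda$, all these derivatives are divisible by $h$, so $gx^\alpha\in A_{\gamma+\vert\alpha\vert}I$.
As $g$ commutes with $K[\xi]$, it follows from (\ref{nn}) that
\[
gA_j\subset A_{\gamma+j}I\quad\text{for all }j.
\]
A suitable $\gamma$--fold commutator of $g$ with the $x_i$ is a non--zero constant.
It is a linear combination of products $x^\alpha gx^\beta$ with $\vert\alpha\vert+\vert\beta\vert=\gamma$.
Hence $1\in A_{2\gamma}I$.\qed
\end{pf}

\begin{lem}\label{fin}
Let $j\ge1$ and $v\in W_j$.
For general $a$, the module $K(s)Av$ is generated over $K(s)[\xi]$ by the $x^\alpha v$ with $\vert\alpha\vert\le2njE$.
\end{lem}
\begin{pf}
We work over the field $K(s)$.
Let $\delta=2jE$, and let $I$ be the space of operators of degree at most $\delta$ that annihilate $v$.
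By (\ref{dim}) and (\ref{ratio}), its codimension in $K(s)A_\delta$ is at most
\[
D\binom{\delta+j+n}{n}<2D\binom{\delta+n}{n}\le\binom{\delta+n+1}{n+1}.
\]
Suppose that $\dim Z(I)>n$.
Then some $n+1$ coordinates are algebraically independent on $Z(I)$.
The monomials of degree at most $\delta$ in these coordinates give $\binom{\delta+n+1}{n+1}$ operators that are linearly independent modulo $I$, a contradiction.
So Lemma \ref{noether} applies to $I$.
The general $a$ can be taken with entries in $K$ because $K$ is infinite.\qed
\end{pf}

The ring $S=K(\xi)[s]$ is a principal ideal domain.
To a submodule $N\subset W$ we associate the $S$--module $K(\xi)N\subset H$.
The following proposition bounds the number of saturation steps that produce it.

\begin{prop}\label{sat}
Let $j\ge1$, $v_1,\dots,v_l\in W_j$, and $N=\sum_iA[s]v_i$.
Put $m=2njE$.
For general $a$, the $S$--module $L=K(\xi)N$ is generated by the $x^\alpha v_i$ with $\vert\alpha\vert\le m$.
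\end{prop}
\begin{pf}
We choose $a$ such that Lemma \ref{fin} holds for $u,v_1,\dots,v_l$.
Let $L_k$ be the $S$--span of the $x^\alpha v_i$ with $\vert\alpha\vert\le k$.
Then $L=\bigcup_kL_k$ and $L_{k+1}=L_k+\sum_ix_iL_k$.
We show that $L_m$ and $L$ agree after localization at each maximal ideal $\mathfrak p$ of $S$.

If $\mathfrak p\cap K[s]=0$, then $K(s)[\xi]\subset S_{\mathfrak p}$, and the claim follows from Lemma \ref{fin}.
Otherwise $\mathfrak p=pS$ for an irreducible $p\in K[s]$.

We first show that $L_{\mathfrak p}$ is finitely generated.
By Lemma \ref{fin}, finitely many relations express the $x^\beta u$ with $\vert\beta\vert=m+1$ through the $x^\alpha u$ with $\vert\alpha\vert\le m$.
Let $0\ne c\in K[s]$ be a common denominator of their coefficients.
The $R[c^{-1}]$--span of these $x^\alpha u$ is stable under the $x_i$, so it contains $A[s]u$.
Applying $T^{-k}$, we see that $A[s]f^{s-k}$ lies in a finitely generated $R[c(s-k)^{-1}]$--module.
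For large $k$, we have $N\subset A[s]f^{s-k}$, and $p$ does not divide $c(s-k)$.
So $L_{\mathfrak p}$ is a submodule of a finitely generated $S_{\mathfrak p}$--module.

Hence $L_{\mathfrak p}$ is free of rank at most $r$, and $L/pL$ has dimension at most $r$ over $S/\mathfrak p$.
The $x_i$ commute with $p$, so they act on $L/pL$.
The images of the $L_k$ therefore form an exhaustive chain of subspaces, which is constant as soon as two consecutive terms agree.
Since $r<2E\le m$, the module $L_m$ maps onto $L/pL$.
The claim follows from Nakayama's Lemma.\qed
\end{pf}

We need a classical estimate for linear equations over $S$; compare G.~Hermann \cite{Her26}.
It is essential that the bound does not depend on the number of unknowns.

\begin{lem}\label{lin}
Let $w_0,\dots,w_k\in R^r$ have entries of degree at most $\lambda$, and put $\lambda'=r\lambda(r\lambda+\lambda+2)$.
\begin{enumerate}
\item If $w_0\in\sum_{i\ge1}Sw_i$, then $hw_0=\sum_{i\ge1}c_iw_i$ for some $0\ne h\in K[\xi]$ and $c_i\in R$, all of degree at most $\lambda'$.
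\item The $S$--module of relations between $w_1,\dots,w_k$ is generated by relations with coefficients in $R$ of degree at most $\lambda'$.
\end{enumerate}
\end{lem}
\begin{pf}
Let $w_1,\dots,w_\rho$ be a basis of the $Q$--span of $w_1,\dots,w_k$, with a non--zero maximal minor $\Delta$.
By Cramer's rule, $\Delta w_i=\sum_{q\le\rho}\Delta_{iq}w_q$ for every $w_i$ in this span, with minors $\Delta_{iq}$ of degree at most $r\lambda$.

Consider an equation $\varepsilon w_0=\sum_{i\ge1}c_iw_i$ over $S$, where $\varepsilon=1$ in case (1) and $\varepsilon=0$ in case (2).
By subtracting multiples of the Cramer relations, we achieve $\deg_sc_i<\deg_s\Delta$ for $i>\rho$.
Then
\[
\Delta c_q=\varepsilon\Delta_{0q}-\sum_{i>\rho}c_i\Delta_{iq}\qquad(q\le\rho),
\]
so $\deg_sc_i\le r\lambda$ for all $i$.
Comparing coefficients of powers of $s$ gives at most $r(r\lambda+\lambda+1)$ linear equations over $K(\xi)$.
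Their coefficients are polynomials in $\xi$ of degree at most $\lambda$.
Both claims follow from Cramer's rule for this system.\qed
\end{pf}

\begin{thm}\label{member}
Let $j\ge1$ and $v_0,v_1,\dots,v_l\in W_j$.
\begin{enumerate}
\item If $v_0\in\sum_{i\ge1}A[s]v_i$, then $v_0=\sum_{i\ge1}P_iv_i$ with operators $P_i\in A[s]$ of degree $\poly(j,D)$.
\item The module $\Syz\subset A[s]^l$ of relations between $v_1,\dots,v_l$ is generated by elements of degree $\poly(j,D)$.
\end{enumerate}
The bounds do not depend on $l$.
\end{thm}
\begin{pf}
Let $m=2njE$, and let $a$ be general.
The elements $v_0$ and $x^\alpha v_i$ with $\vert\alpha\vert\le m+1$ lie in $W_{j+m+1}$.
By Proposition \ref{coord}, we may regard them as vectors in $R^r$ of degree $\poly(j,D)$ and apply Lemma \ref{lin}.
Since $W\subset H$, every $R$--linear relation between these vectors holds in $W$.
Below, $\lambda=\poly(j,D)$ is a sufficiently large bound, independent of $a$.

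(1) By Proposition \ref{sat}, $v_0$ is an $S$--linear combination of the $x^\alpha v_i$ with $\vert\alpha\vert\le m$.
By Lemma \ref{lin}, the space
\[
I=\Bigl\{P\in A_\lambda\;\Big\vert\;Pv_0\in\sum_{i\ge1}A[s]_\lambda v_i\Bigr\}
\]
contains a non--zero element of $K[\xi]$.
This holds for general $a$, and $I$ does not depend on $a$.
By Lemma \ref{unit}, $1\in A_{2\lambda(n\lambda+1)}I$.
Applying this identity to $v_0$ gives operators $P_i$ of degree at most $\lambda+2\lambda(n\lambda+1)$.

(2) Let $\Syz'$ be the submodule generated by the elements of $\Syz$ of degree at most $\lambda$.
Let $e_1,\dots,e_l$ be the classes of the unit vectors in
\[
G=K(\xi)\otimes_{K[\xi]}\bigl(A[s]^l/\Syz'\bigr).
\]
By Lemma \ref{lin}, every $S$--linear relation between the $x^\alpha v_i$ with $\vert\alpha\vert\le m+1$ also holds between the $x^\alpha e_i$.
By Proposition \ref{sat}, the $S$--span of the $x^\alpha e_i$ with $\vert\alpha\vert\le m$ is therefore stable under $x_1,\dots,x_n$, and so equals $G$.
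It follows that the map $G\to H$, $e_i\mapsto v_i$, is injective.

Now let $z\in\Syz$.
Its class in $G$ is zero.
Hence the left ideal $\{P\in A\mid Pz\in\Syz'\}$ contains a non--zero element of $K[\xi]$, for general $a$.
By Lemma \ref{unit}, it contains $1$.\qed
\end{pf}

To apply the theorem to (\ref{fe}), we bound the degree of $b_f$ by Bernstein's method.

\begin{lem}\label{degb}
We have $\deg b_f\le dE$.
\end{lem}
\begin{pf}
We may assume that $K$ is algebraically closed.
Let $M=A[s]u$ and $M_j=A[s]_ju\subset W_j$.
Then $b_f$ is the minimal polynomial of $s$ on $M/TM$.
Multiplying successively by its linear factors, we obtain a chain of submodules of $M/TM$ with $\deg b_f$ non--zero quotients.
By Bernstein's inequality, the image of $M_j$ in $M/TM$ has dimension at least $(\deg b_f+o(1))\,j^n/n!$.

On the other hand, $TM_{j-d}\subset M_j\cap TM$, and $T$ is injective.
So this image has dimension at most $\dim M_j-\dim M_{j-d}$.
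Summing over $j=d,2d,\dots,kd$ gives
\[
\dim M_{kd}\ge(\deg b_f+o(1))\frac{d^nk^{n+1}}{(n+1)!}.
\]
The claim follows from (\ref{dim}) as $k\to\infty$.\qed
\end{pf}

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property.
Let $f$ be a polynomial of degree $d\ge1$ in $n$ variables over a field of characteristic zero.
\begin{enumerate}
\item There is an operator $P\in A[s]$ of total degree at most $(d+1)^{Cn}$ such that $Pf^{s+1}=b_f(s)f^s$.
\item The left ideal $\Ann_{A[s]}f^s$ is generated by operators of total degree at most $(d+1)^{Cn}$.
\end{enumerate}
\end{thm}
\begin{pf}
By Lemma \ref{degb}, $b_f(s)f^s$ and $f^{s+1}$ lie in $W_{dE}$.
So (1) follows from Theorem \ref{member}(1).
For (2), we apply Theorem \ref{member}(2) to $u\in W_1$.\qed
\end{pf}

\begin{rem}
The lattice $L=K(\xi)A[s]u$ plays the part of the saturated Brieskorn lattice in Malgrange's theorem.
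For general $a$, the polynomial $b_f$ is the minimal polynomial of $s$ on $L/TL$, whatever the singularities of $f$ are.
Indeed, with $M=A[s]u$, the $A$--module $M/TM$ is holonomic, so it is finite over $K[\xi]$ by Lemma \ref{noether}.
Its $K[\xi]$--torsion is an $A$--submodule with non--zero annihilator, and vanishes because $A$ is simple.
Hence $M/TM$ embeds in its localization $L/TL$.
\end{rem}

\begin{exmp}
In Example \ref{run}, let $L^{(i)}=Sx^iu+Sx^{i+1}u$.
Then $L=L^{(0)}$ and $TL=L^{(d)}$, and $L^{(i)}/L^{(i+1)}\cong S/(ds+i+1)$.
We recover $b_f=\prod_{i=1}^d(s+\frac id)$.
\end{exmp}

\section{Examples and complexity}\label{ex}

Theorem \ref{main} reduces the computation of $b_f$ to one system of linear equations over $K$.
The matrix $a$ occurs only in the proof and does not have to be found.

\begin{alg}\label{alg}\
\begin{tabbing}
\quad\=\quad\=\kill
\textbf{proc} $\BS(f\in K[x])$\\
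\>$J:=(d+1)^{Cn}$\\
\>$G:=$ a basis of the kernel of $A[s]_J\to W_J$, $P\mapsto Pf^s$\\
\>$Y:=\{(P,b)\in A[s]_J\times K[s]_{\le J}\mid Pf^{s+1}=bf^s\text{ in }W_{J+d}\}$\\
\>choose $(P,b)\in Y$ with $b$ monic of least degree\\
\>\textbf{return} $b,P,G$.
\end{tabbing}
\end{alg}

\begin{cor}\label{time}
Algorithm \ref{alg} returns $b_f$, an operator $P$ with $Pf^{s+1}=b_f(s)f^s$, and generators of $\Ann_{A[s]}f^s$.
It uses $(d+1)^{O(n^2)}$ operations in $K$.
If $f\in\ZZ[x]$ has coefficients of bit length at most $\tau$, it uses $\tau^{O(1)}(d+1)^{O(n^2)}$ bit operations.
\end{cor}
\begin{pf}
For every $(P,b)\in Y$, the polynomial $b$ is a multiple of $b_f$.
By Theorem \ref{main}, $b_f$ itself occurs and $G$ generates the annihilator.
All spaces involved have dimension $J^{O(n)}=(d+1)^{O(n^2)}$.
The matrices are obtained by repeated differentiation and multiplication, and over $\ZZ$ their entries have bit length $(\tau J)^{O(1)}$.
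Linear systems can be solved in polynomial time.\qed
\end{pf}

The rational roots of $b_f$ can be found within the same time.
They give the log canonical threshold and the minimal exponent of the hypersurface $f=0$.
By M.~Musta\c t\u a \cite{Mus22}, the Bernstein--Sato polynomial of an ideal $\langle f_1,\dots,f_l\rangle$ is $b_g(s)/(s+1)$ with $g=\sum_iy_if_i$.
So it can be computed in time single exponential in $n+l$.

The following example shows that the exponent in Theorem \ref{main}(1) must grow linearly with $n$.
It also shows that no algorithm writes down $b_f$ in less than single exponential time.

\begin{exmp}
Let $d=2m\ge4$ and
\[
f=x_1^{2m}+\sum_{i=1}^{n-1}(x_i-x_{i+1}^m)^2.
\]
We use the coordinates $y_i=x_i-x_{i+1}^m$ of weight $\frac12$ for $i<n$, and $y_n=x_n$ of weight $\frac1{2m^n}$.
Then $f$ is semiquasihomogeneous with principal part $y_1^2+\dots+y_{n-1}^2+y_n^{2m^n}$.
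So it has a singularity of type $A_{2m^n-1}$ at the origin.
The local Bernstein--Sato polynomial
\[
(s+1)\prod_{i=1}^{2m^n-1}\Bigl(s+\frac{n-1}2+\frac i{2m^n}\Bigr)
\]
divides $b_f$.
The degree in $s$ of $Pf^{s+1}/f^s$ is at most $\deg P$.
Hence every solution of (\ref{fe}) with $b\ne0$ satisfies
\[
\deg P\ge\deg b_f\ge2(d/2)^n.
\]
\end{exmp}

\section{Cohomology of projective varieties}\label{coh}

Let $K=\CC$, and let $Z\subset\PP^n$ be a reduced hypersurface.
The sheaf $\cO(*Z)$ of rational functions with poles along $Z$ carries M.~Saito's Hodge filtration $F_k\cO(*Z)$, $k\ge0$, by coherent submodules.
We use the following facts.

\begin{enumerate}
\item[(H1)] $F_k\cO(*Z)\subset\cO((k+1)Z)$, and $F_k\cO(*Z)\subset F_k\cO(*Z')$ for $Z\subset Z'$ \cite{Sai90,Sai93}.
\item[(H2)] For $k\ge0$, the inclusion of the subcomplex with terms $\Omega^p\otimes F_{k+p}\cO(*Z)$ in the de Rham complex $\Omega^\bullet(*Z)$ is a quasi--isomorphism.
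This follows from the comparison with the logarithmic de Rham complex of a resolution \cite{Sai90,MP19}.
\item[(H3)] $H^i(\PP^n,F_k\cO(*Z)\otimes\cO(-j))=0$ for $i>0$ and $j\le n+1$, by M.~Musta\c t\u a and M.~Popa \cite[Sec.~25]{MP19}.
\item[(H4)] Let $f$ be a reduced equation of $Z$ in an affine chart.
With $t=T$ and $s=-\partial_tt$, the module $W$ carries the $V$--filtration of Kashiwara and Malgrange.
This is a discrete, exhaustive, decreasing filtration by $A[s]$--modules.
The operator $s+\alpha$ is nilpotent on $\mathrm{Gr}_V^\alpha W$, and $f^{s+1}\in V^1W$.
If $gf^s\in V^1W$ and $\deg_sg\le k$, then $g(-1,x)f^{-1}$ is a section of $F_k\cO(*Z)$, by \cite[Thm.~A]{MP20}.
\end{enumerate}

The bound for $\deg b_f$ gives a converse to the first inclusion in (H1).

\begin{lem}\label{pole}
If $\deg Z\le d$, then $\cO(kZ)\subset F_{kdE}\cO(*Z)$ for all $k\ge1$.
\end{lem}
\begin{pf}
We work in an affine chart that meets $Z$, with $f$ as in (H4).
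Let $B=\prod_{i=0}^{k-1}b_f(s-i)$.
By (\ref{fe}),
\[
B(s)f^{s-k+1}\in A[s]f^{s+1}\subset V^1W.
\]
We write $B=(s+1)^qc(s)$ with $c(-1)\ne0$.
The operator $s+1$ is injective on $W/V^1W$, so $c(s)f^{s-k+1}\in V^1W$.
By Lemma \ref{degb}, $\deg c\le kdE$.
By (H4), $c(-1)f^{-k}$ is a section of $F_{kdE}\cO(*Z)$.\qed
\end{pf}

Let $g_1,\dots,g_l\in\ZZ[x_0,\dots,x_n]$ be non--constant forms of degree at most $d$, with coefficients of bit length at most $\tau$.
Let $X\subset\PP^n$ be their common zero set and $U=\PP^n\setminus X$.

\begin{thm}
All Betti numbers of $X$ and of $U$ can be computed with $(l\tau)^{O(1)}(2nd)^{O(n^2)}$ bit operations.
\end{thm}
\begin{pf}
After discarding linearly dependent forms, $l\le(d+1)^{n+1}$.
For $\emptyset\ne I\subset\{1,\dots,l\}$, let $D_I$ be the divisor of $\prod_{i\in I}g_i$ and $Z_I$ its support.
The open sets $\PP^n\setminus Z_I$ are affine.
By Grothendieck's comparison theorem, $H^*(U,\CC)$ is the cohomology of the total \v Cech--de Rham complex $\mathcal C$ with terms $\Gamma(\PP^n,\Omega^p(*Z_I))$.
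For $k\ge0$, let $\mathcal F_k\subset\mathcal P_k\subset\mathcal C$ be the subcomplexes with terms
\[
\Gamma\bigl(\PP^n,\Omega^p\otimes F_{k+p}\cO(*Z_I)\bigr)\subset\Gamma\bigl(\PP^n,\Omega^p((k+p+1)D_I)\bigr).
\]
They are well defined by (H1).

The Koszul complex gives a left resolution of $\Omega^p$ by sums of the line bundles $\cO(-j)$ with $p+1\le j\le n+1$.
By (H3), the sheaves $\Omega^p\otimes F_{k+p}\cO(*Z_I)$ therefore have no higher cohomology.
By (H2), the inclusion $\mathcal F_k\subset\mathcal C$ is a quasi--isomorphism for every $k\ge0$.

The cohomology in degrees $i\le2n$ involves only sets with $\vert I\vert\le2n+2$.
For these sets, $\deg Z_I\le d'$ and $D_I\le d'Z_I$, where $d'=(2n+2)d$.
We put
\[
\kappa=(n+1)^2d'^2(d'+1)^n.
\]
By Lemma \ref{pole}, $\cO((n+1)D_I)\subset F_\kappa\cO(*Z_I)$.
In total degrees up to $2n+1$, we thus have
\[
\mathcal F_0\subset\mathcal P_0\subset\mathcal F_\kappa\subset\mathcal P_\kappa\subset\mathcal C.
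\]
For $i\le2n$, the map $H^i(\mathcal P_0)\to H^i(\mathcal F_\kappa)\cong H^i(U,\CC)$ is therefore surjective, and $H^i(\mathcal F_\kappa)\to H^i(\mathcal P_\kappa)$ is injective.
Hence
\[
b_i(U)=\mathrm{rank}\bigl(H^i(\mathcal P_0)\to H^i(\mathcal P_\kappa)\bigr).
\]
The sections of $\Omega^p(j)$ are the polynomial $p$--forms of degree $j$ killed by contraction with the Euler field.
So in these degrees $\mathcal P_0$ and $\mathcal P_\kappa$ are explicit complexes, defined over $\mathbb Q$, of dimension $(2nd)^{O(n^2)}$.
The rank is found by linear algebra within the stated time.

The dimension of $X$ can be computed within the same time \cite{Chi96}.
For $i\le2\dim X$, the restriction $H^i(\PP^n,\CC)\to H^i(X,\CC)$ is injective.
The exact sequence for cohomology with compact supports and Poincar\'e duality on $U$ then give
\[
b_i(X)=b_i(\PP^n)+b_{2n-1-i}(U)\qquad(0\le i\le2\dim X).
\]
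All other Betti numbers of $X$ vanish.\qed
\end{pf}

\end{document}
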